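\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lp}{(-\Delta)^s_p}
\newcommand{\one}{\mathbf{1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Power concavity for nonlocal problems with singular nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ solve $\Lp u=u^{-\gamma}$, $\gamma\geq0$, in a bounded convex domain of any dimension, with zero exterior datum. We prove that $u^{(\gamma+p-1)/(sp)}$ is concave whenever $1<p\leq 2/(1-s)$, and that this exponent is optimal. The case $p=2$, $\gamma=0$ settles Kulczycki's conjecture on the fractional torsion function. We also obtain Brunn--Minkowski inequalities. In the opposite direction, we show that the concavity fails for large $p$, and that the first eigenfunction of a convex domain need not be log-concave.
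\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $s\in(0,1)$ and $p\in(1,\infty)$, and let $\Omega\subset\R^N$ be a bounded convex open set. We study the shape of the solution to
\begin{equation}\label{prob}
\begin{cases}
\Lp u=\dfrac{f(x)}{u^\gamma} & \text{in }\Omega,\\
u>0 & \text{in }\Omega,\\
u=0 & \text{in }\R^N\setminus\Omega,
\end{cases}
\end{equation}
where, with $J(t):=|t|^{p-2}t$,
\begin{equation}\label{pv}
\Lp u(x):=2\lim_{\e\searrow0}\int_{|y|>\e}\frac{J(u(x)-u(x+y))}{|y|^{N+sp}}\,dy .
\end{equation}
For $\gamma>0$, Canino, Montoro, Sciunzi and Squassina \cite{CMSS} proved existence and uniqueness, and deduced that $u$ inherits the symmetries of $\Omega$ and $f$. Boundary regularity was studied in \cite{AGW}, and recent symmetry results for $\Lp$ can be found in \cite{BRS,YZ}. Our aim is to show that $u$ also inherits the \emph{convexity} of $\Omega$.

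In the local case $s=1$ this is a classical subject. Makar-Limanov \cite{ML} proved that the square root of the torsion function of a planar convex domain is concave, and Brascamp and Lieb \cite{BL} proved that the first eigenfunction is log-concave. Korevaar \cite{Ko} and Kennington \cite{Ke} developed a maximum principle for such questions, which Sakaguchi \cite{Sa} carried over to the $p$-Laplacian. The related Brunn--Minkowski inequalities for the torsional rigidity are due to Borell \cite{Bo} and to Colesanti, Cuoghi and Salani \cite{CCS}. See \cite{GS} for weights, singular terms and further references.

Much less is known for $s<1$. The operator sees $u$ on all of $\R^N$, where no positive power of $u$ is concave, and the local arguments break down. The closest earlier result is due to Kulczycki \cite{Ku}: the solution of $(-\Delta)^{1/2}u=1$ in a \emph{planar} convex domain is concave. His proof uses the harmonic extension and a theorem of Lewy on harmonic functions of three variables. He conjectured that, in every dimension, the solution of $(-\Delta)^su=1$ is concave for $s\leq1/2$, and that $u^{1/(2s)}$ is concave for $s>1/2$. The extension for $s=1/2$ is also used in \cite{NR} for the capacitary potential. Partial concavity of the first eigenfunction in intervals and rectangles is proved in \cite{BKM}, and perturbative results for $s$ close to $1$ are given in \cite{GS}. For $p\neq2$, or for $\gamma>0$, we know of no earlier concavity theorem valid in all convex domains.

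We work with the following notion of solution.

\begin{definition}\label{def}
Let $f\in C(\Omega)$ be positive and bounded. A solution to \eqref{prob} is a function $u\in C(\R^N)\cap W^{s,p}_{\rm loc}(\Omega)$, positive in $\Omega$ and zero elsewhere, such that
\[
\int_{\R^{2N}}\frac{J(u(x)-u(y))\,(\varphi(x)-\varphi(y))}{|x-y|^{N+sp}}\,dx\,dy=\int_\Omega \frac{f}{u^{\gamma}}\,\varphi\,dx\qquad\text{for all }\varphi\in C^\infty_c(\Omega).
\]
\end{definition}

The solution constructed in \cite{CMSS} is of this kind, see Section~\ref{sec:ex}. We take $f=h^\beta$ with $h$ positive and concave, so that $\beta=0$ gives $f\equiv1$. Our assumptions are
\begin{equation}\label{H}
1<p\leq\frac{2}{1-s},\qquad 0\leq\beta\leq1,\qquad \gamma\geq-\frac{(1-\beta)(p-1)}{1+sp}.
\end{equation}
The first one holds for every $s$ when $p\leq2$, and the last one holds for every $\gamma\geq0$. We set
\[
\alpha:=\frac{sp+\beta}{\gamma+p-1}.
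\]

\begin{theorem}[Concavity]\label{main}
Assume \eqref{H}, and let $f=h^\beta$ with $h$ positive and concave in $\Omega$. Then \eqref{prob} has at most one solution $u$, exactly one if $N\geq2$, and $u^{1/\alpha}$ is concave in $\Omega$. In particular, the superlevel sets of $u$ are convex.
\end{theorem}

For $p=2$ and $\beta=\gamma=0$, the function $u$ is a multiple of the mean exit time from $\Omega$ of the isotropic $2s$-stable process. The theorem says that $u^{1/(2s)}$ is concave for all $s$ and $N$. This proves Kulczycki's conjecture, in a stronger form when $s<1/2$. For $f\equiv1$ the theorem also shows that $u^{(\gamma+p-1)/p}=(u^{1/\alpha})^s$ is concave. This is the function through which the boundary condition is imposed in \cite{CMSS} for $\gamma>1$.

Theorem~\ref{main} follows from a comparison between solutions in three different domains.

\begin{theorem}[Minkowski combinations]\label{mink}
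Assume \eqref{H}, and let $\lambda_0,\lambda_1>0$ with $\lambda_0+\lambda_1=1$. Let $\Omega_0,\Omega_1,\Omega$ be bounded convex open sets with $\lambda_0\Omega_0+\lambda_1\Omega_1\subset\Omega$, and let $h_0,h_1,h$ be positive concave functions on them such that
\begin{equation}\label{hh}
h(\lambda_0x_0+\lambda_1x_1)\geq\lambda_0h_0(x_0)+\lambda_1h_1(x_1)\qquad\text{for }x_i\in\Omega_i.
\end{equation}
If $u_0,u_1,u$ solve \eqref{prob} in $\Omega_0,\Omega_1,\Omega$ with data $h_0^\beta,h_1^\beta,h^\beta$, then
\[
u(\lambda_0x_0+\lambda_1x_1)^{1/\alpha}\geq\lambda_0u_0(x_0)^{1/\alpha}+\lambda_1u_1(x_1)^{1/\alpha}\qquad\text{for }x_i\in\Omega_i.
\]
\end{theorem}

The exponent $1/\alpha$ cannot be raised. Moreover, two features of the local theory are lost: Sakaguchi's theorem holds for all $p$, and the Brascamp--Lieb theorem covers the eigenvalue problem, which formally corresponds to $\gamma=1-p$.

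\begin{theorem}[Optimality]\label{opt}
Let $\beta=0$.
\begin{itemize}
\item[(i)] Assume \eqref{H} and $N\geq2$. For every $a\in(0,\alpha)$ there is a bounded convex domain in which $u^{1/a}$ is not concave.
\item[(ii)] Let $N=1$, $\Omega=(0,2)$ and $\gamma=0$. For every $s$ and all sufficiently large $p$, the solution $u\in W^{s,p}_0(\Omega)$ is such that $u^{1/\alpha}$ is not concave.
\item[(iii)] For all $s$, $p$ and $N\geq2$, there is a bounded convex domain whose first Dirichlet eigenfunction for $\Lp$ is not log-concave.
\end{itemize}
\end{theorem}

We do not prove that the endpoints in \eqref{H} are the best possible ones.

The scheme of the proof of Theorem~\ref{mink}, a maximum principle in several points, goes back to \cite{Ko,Ke}; for the version with three domains see \cite{Sal}. The new ingredient is Proposition~\ref{key}, a convexity inequality for the operator. We read $-\Lp(v^\alpha)(x)$ as a weighted volume of the subgraph of $v$. Below the height $v(x)$ we slice the subgraph by horizontal half-lines, and above this height we slice it by rays issuing from $(x,v(x))$. Under \eqref{H} the weight is nonincreasing along each of these lines, so the one-dimensional Brunn--Minkowski inequality applies. Slicing by rays is used in a related way, for homogeneous measures, by Milman and Rotem \cite{MR}. The argument needs no extension problem and no regularity beyond continuity.

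Here is a direct consequence of Theorem~\ref{mink}.

\begin{theorem}[Brunn--Minkowski inequality]\label{BM}
Assume \eqref{H} with $\beta=0$, and let $N\geq2$ and $r>0$. Set $T(\Omega):=\int_\Omega u^r\,dx$, where $u$ solves \eqref{prob}. Then, for all bounded convex open sets $\Omega_0,\Omega_1$ and all $\lambda\in(0,1)$,
\[
T\big((1-\lambda)\Omega_0+\lambda\Omega_1\big)^{\frac1{N+\alpha r}}\geq(1-\lambda)\,T(\Omega_0)^{\frac1{N+\alpha r}}+\lambda\,T(\Omega_1)^{\frac1{N+\alpha r}}.
\]
\end{theorem}

For $\gamma=0$ and $r=1$, the functional $T$ is the fractional $p$-torsional rigidity.

\section{Pointwise inequalities}

We write $[w]$ for the Gagliardo seminorm of $w$ in $\R^N$, and $W^{s,p}_0(\Omega)$ for the functions of $W^{s,p}(\R^N)$ that vanish outside $\Omega$. The characteristic function of $A$ is $\one_A$. By mollification, the test functions in Definition~\ref{def} may be taken in $W^{s,p}(\R^N)$, with compact support in $\Omega$.

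Fix an even integer $k\geq p/(p-1)$. We say that $w$ is \emph{touched from below at $x$ with slope $\xi$} if, for some $C$ and all small $y$,
\begin{align*}
w(x+y)&\geq w(x)+\xi\cdot y-C|y|^2 &&\text{in case }\xi\neq0,\\
w(x+y)&\geq w(x)-C|y|^k &&\text{in case }\xi=0.
\end{align*}
It is \emph{touched from above} with slope $\xi$ if $-w$ is touched from below with slope $-\xi$. If $w(x)>0$, either property passes to $w^a$, $a>0$, with slope $aw(x)^{a-1}\xi$.

The next lemma is a variant of results in \cite{CS,KKL}. We include the proof.

\begin{lemma}[Touching lemma]\label{touch}
Let $g\in C(\Omega)$, and let $w\in C(\R^N)\cap L^\infty(\R^N)\cap W^{s,p}_{\rm loc}(\Omega)$ be a weak solution of $\Lp w=g$ in $\Omega$. If $w$ is touched from below at $x_0\in\Omega$ with slope $\xi$, then
\begin{equation}\label{int}
\int_{B_1}\frac{|J(w(x_0)-w(x_0+y))+J(\xi\cdot y)|}{|y|^{N+sp}}\,dy<\infty,
\end{equation}
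the limit \eqref{pv} exists at $x_0$, and $\Lp w(x_0)\geq g(x_0)$. If $w$ is touched from above, the same holds with $\Lp w(x_0)\leq g(x_0)$.
\end{lemma}

\begin{proof}
It suffices to prove the first statement, with $x_0=0$. Set $\psi(x):=w(0)+\xi\cdot x-(C+1)|x|^2$ if $\xi\neq0$, and $\psi(x):=w(0)-(C+1)|x|^k$ if $\xi=0$. Choose $r<1$ such that $\overline B_r\subset\Omega$, $\psi<w$ in $\overline B_r\setminus\{0\}$, and $|\nabla\psi|\geq|\xi|/2$ in $B_r$. Put
\[
R(x,y):=J(\psi(x)-\psi(x+y))+J(\nabla\psi(x)\cdot y).
\]
We claim that
\begin{equation}\label{R}
\int_{|y|<\e}\frac{|R(x,y)|}{|y|^{N+sp}}\,dy\leq C\e^{p-sp}\qquad\text{for }|x|<r,\ \e\leq r.
\end{equation}
Write $R=J(a+b)-J(a)$, with $a=-\nabla\psi(x)\cdot y$ and $|b|\leq C|y|^2$, and recall that
\[
|J(a+b)-J(a)|\leq C|b|(|a|+|b|)^{p-2}.
\]
If $p\geq2$, this gives $|R|\leq C|y|^p$. If $p<2$, we use $|R|\leq C|b||a|^{p-2}$ and the integrability of $\omega\mapsto|\omega_1|^{p-2}$ on $S^{N-1}$. This is enough when $\xi\neq0$. When $\xi=0$ and $|y|\leq|x|$, we have $|b|\leq C|x|^{k-2}|y|^2$, and so
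\[
|R|\leq C|x|^{k(p-1)-p}\,|y|^p\,\Big|\frac{x}{|x|}\cdot\frac y{|y|}\Big|^{p-2}.
\]
When $\xi=0$ and $|y|>|x|$, we have $|R|\leq C|y|^{k(p-1)}$. Since $k(p-1)\geq p$, the claim follows.

Fix $\e<r/2$, and let $L_\e w(x)$ be twice the integral in \eqref{pv} for $w$. It is continuous in $x$. We test the equation with $\varphi_\delta:=(\psi+\delta-w)^+\one_{B_r}$. This function is nontrivial, and its support shrinks to $\{0\}$ as $\delta\searrow0$. Let $\delta$ be small, $|x-y|<\e$ and $\varphi_\delta(x)\neq\varphi_\delta(y)$. Then $x,y\in B_r$, and $\varphi_\delta(x)-\varphi_\delta(y)$ has the sign of $(\psi-w)(x)-(\psi-w)(y)$. Hence
\[
J(w(x)-w(y))(\varphi_\delta(x)-\varphi_\delta(y))\leq J(\psi(x)-\psi(y))(\varphi_\delta(x)-\varphi_\delta(y)).
\]
Integrate the right-hand side against the kernel over $\{\eta<|x-y|<\e\}$, use the symmetry in $(x,y)$ and the oddness of $J(\nabla\psi(x)\cdot y)$ in $y$, and let $\eta\to0$. By \eqref{R}, the result is at most $C\e^{p-sp}\int\varphi_\delta$. Therefore
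\[
\int g\,\varphi_\delta\,dx\leq\int\big(L_\e w+C\e^{p-sp}\big)\varphi_\delta\,dx .
\]
Dividing by $\int\varphi_\delta$ and letting $\delta\to0$, we obtain
\begin{equation}\label{Le}
g(0)\leq L_\e w(0)+C\e^{p-sp}.
\end{equation}
Finally, set $R_w(y):=J(w(0)-w(y))+J(\xi\cdot y)$. In $B_r$ we have $R_w\leq R(0,\cdot)$, so the positive part of $R_w|y|^{-N-sp}$ is integrable there. Moreover,
\[
L_\e w(0)=L_rw(0)+2\int_{\e<|y|<r}\frac{R_w(y)}{|y|^{N+sp}}\,dy
\]
is bounded below as $\e\to0$, by \eqref{Le}. This proves \eqref{int} and the existence of the limit. Letting $\e\to0$ in \eqref{Le} concludes the proof.
\end{proof}

\section{Existence of solutions}\label{sec:ex}

We use two results of Iannizzotto, Mosconi and Squassina \cite[Theorem 1.1 and Section 5]{IMS}, for $N\geq2$.
\begin{itemize}
\item[(a)] If $D$ is a bounded $C^{1,1}$ domain, $w\in W^{s,p}_0(D)$ and $\Lp w\in L^\infty(D)$, then $w$ is H\"older continuous in $\R^N$.
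\item[(b)] If $w$ is bounded in $\R^N$ and $|\Lp w|\leq K$ weakly in a ball, then $w$ satisfies a H\"older estimate in the ball of half the radius, with a constant controlled by $K$, $\|w\|_\infty$ and the radius.
\end{itemize}

\begin{proposition}\label{exist}
Let $N\geq2$ and $\gamma>1-p$, and let $f\in C(\Omega)$ be positive and bounded. Then \eqref{prob} has a solution.
\end{proposition}

\begin{proof}
Let $\tau\in W^{s,p}_0(\Omega)$ solve $\Lp\tau=1$. Fix a smooth bounded domain $D\subset\{x_N>0\}$ which contains the upper half of the ball of radius $\operatorname{diam}\Omega$ centered at $0$. Given $x_0\in\partial\Omega$, by convexity a rigid motion takes $x_0$ to $0$ and $\Omega$ into $D$. By weak comparison with the torsion function of $D$ and by (a), $\tau$ is bounded and tends to $0$ at $\partial\Omega$.

Consequently, let $w\in W^{s,p}_0(\Omega)$ be nontrivial, with $\Lp w$ nonnegative and bounded. Then $0\leq w\leq C\tau$, and $w\in C(\R^N)$ by (b). If moreover $\Lp w$ is continuous, then $w>0$ in $\Omega$. Indeed, at an interior zero Lemma~\ref{touch} would force $w\equiv0$.

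\emph{The case $\gamma\leq0$.} Let $q:=-\gamma<p-1$ and $g(t):=\min\{t^+,M\}^q$, with $g\equiv1$ if $q=0$. The functional $\frac1p[w]^p-\int_\Omega f\int_0^wg$ has a nontrivial minimizer $u\in W^{s,p}_0(\Omega)$. By comparison, $u\leq(M^q\sup f)^{1/(p-1)}\tau$, which is at most $M$ for large $M$. Hence $u$ solves \eqref{prob}.

\emph{The case $\gamma>0$.} We follow \cite{CMSS}. Let $u_n\in W^{s,p}_0(\Omega)$ be the unique solution of
\[
\Lp u_n=f\,(u_n^++1/n)^{-\gamma},
\]
obtained by convex minimization. The functions $u_n$ are continuous and positive in $\Omega$. Testing with $(u_n-u_{n+1})^+$ shows that they increase with $n$. Given $\delta>0$, let $c_\delta:=(\delta^{-\gamma}\sup f)^{1/(p-1)}$. Testing with $(u_n-\delta-c_\delta\tau)^+$ and with $(u_n-\delta)^+$ gives
\[
u_n\leq\delta+c_\delta\tau,\qquad [(u_n-\delta)^+]^p\leq\delta^{-\gamma}\int_\Omega fu_n\,dx\leq C_\delta .
\]
Thus $u:=\lim u_n$ is bounded and tends to $0$ at $\partial\Omega$. Since $u_n\geq u_1>0$, the sequence is bounded in $W^{s,p}_{\rm loc}(\Omega)$ and the right-hand sides are locally bounded. So $u\in C(\R^N)\cap W^{s,p}_{\rm loc}(\Omega)$, by (b) and Fatou's lemma.

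Let $\varphi\in C_c^\infty(\Omega)$, and let $U\Subset\Omega$ be a neighborhood of its support. On $U\times U$, the functions $J(u_n(x)-u_n(y))|x-y|^{-(N+sp)/p'}$ are bounded in $L^{p'}$ and converge pointwise, hence weakly. Dominated convergence applies to the remaining terms. Therefore $u$ solves \eqref{prob}.
\end{proof}

For $\gamma>0$ and large $n$, the $u_n$ are the approximations used in \cite{CMSS}. Under the hypotheses of that paper, $u$ is therefore the solution found there.

\section{Proof of the concavity results}

Throughout this section we assume \eqref{H}. Note that its last condition is equivalent to $\gamma>1-p$ together with
\begin{equation}\label{al}
\alpha(p-1)\leq1+sp .
\end{equation}
We set $G(t):=J(t^\alpha-1)$ for $t\geq0$. This function is increasing and locally absolutely continuous, and $G'(t)=\alpha(p-1)|t^\alpha-1|^{p-2}t^{\alpha-1}$.

\subsection{A convexity inequality for the operator}

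\begin{lemma}\label{mono}
The function $t\mapsto(t-1)^{-sp}G'(t)$ is nonincreasing on $(1,\infty)$.
\end{lemma}

\begin{proof}
Its logarithmic derivative, multiplied by $t$, is
\[
Q:=-spA+(p-2)B+\alpha-1,\qquad A:=\frac t{t-1}>1,\quad B:=\frac{\alpha t^\alpha}{t^\alpha-1}>\alpha .
\]
If $p\leq2$, then $Q\leq\alpha(p-1)-1-sp\leq0$ by \eqref{al}. If $p>2$, we write
\[
Q=(p-2)(B-A)-(2-p+sp)A+\alpha-1,
\]
where $2-p+sp\geq0$ by \eqref{H}. For $\alpha\leq1$ we have $1-t^{-\alpha}\geq\alpha(1-t^{-1})$, that is $B\leq A$, so $Q\leq0$. For $\alpha>1$ we have $t^\alpha-1\geq\alpha(t-1)$, that is $B-A\leq\alpha-1$, so again $Q\leq\alpha(p-1)-1-sp\leq0$.
\end{proof}

In the next two statements, $\mu_0,\mu_1\geq0$ and $\mu_0+\mu_1=1$.

\begin{lemma}\label{oned}
Let $A,A_0,A_1\subset[0,\infty)$ be closed, with $0\in A_0\cap A_1$ and $\mu_0A_0+\mu_1A_1\subset A$. Set $\chi:=\one_A-\mu_0\one_{A_0}-\mu_1\one_{A_1}$. If $\varrho\geq0$ is nonincreasing on $(0,\infty)$ and $\varrho\chi$ is integrable, then $\int_0^\infty\varrho\chi\,dr\geq0$.
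\end{lemma}

\begin{proof}
For $R>0$, the sets $A_i\cap[0,R]$ are compact and nonempty, and their combination with weights $\mu_i$ lies in $A\cap[0,R]$. The Brunn--Minkowski inequality on the line gives $\int_0^R\chi\geq0$. For $\ell>0$, the set $\{\varrho>\ell\}$ is empty or an interval with left endpoint $0$, and $\chi$ is integrable on it. By Fubini's theorem, $\int\varrho\chi=\int_0^\infty\big(\int_{\{\varrho>\ell\}}\chi\big)\,d\ell\geq0$.
\end{proof}

\begin{proposition}\label{key}
Let $\phi,\phi_0,\phi_1:\R^N\to[0,\infty)$ be continuous and equal to $1$ at the origin. Assume that
\begin{equation}\label{rel}
\phi(\mu_0y_0+\mu_1y_1)\geq\mu_0\phi_0(y_0)+\mu_1\phi_1(y_1)\qquad\text{whenever }\phi_0(y_0)>0,\ \phi_1(y_1)>0,
\end{equation}
and that $|G(\phi)-G(\phi_i)|\,|y|^{-N-sp}\in L^1(\R^N)$ for $i=0,1$. Then
\begin{equation}\label{keyineq}
\int_{\R^N}\frac{G(\phi)-\mu_0G(\phi_0)-\mu_1G(\phi_1)}{|y|^{N+sp}}\,dy\geq0 .
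\end{equation}
\end{proposition}

\begin{proof}
For $\omega\in S^{N-1}$, $r\geq0$ and $t>0$, set
\[
\chi_\omega(r,t):=\one_{\{\phi(r\omega)\geq t\}}-\mu_0\one_{\{\phi_0(r\omega)\geq t\}}-\mu_1\one_{\{\phi_1(r\omega)\geq t\}} .
\]
The integral in \eqref{keyineq} equals
\[
\int_{S^{N-1}}\int_0^\infty\int_0^\infty\chi_\omega(r,t)\,G'(t)\,r^{-1-sp}\,dt\,dr\,d\omega .
\]
It converges absolutely, because $\int_0^\infty|\chi_\omega|G'\,dt\leq\sum_i\mu_i|G(\phi)-G(\phi_i)|(r\omega)$. We split it at $t=1$.

\emph{The region $t<1$.} Fix $\omega$ and $t$. Let $A:=\{r\geq0:\phi(r\omega)\geq t\}$, and define $A_0,A_1$ in the same way. These sets are closed and contain $0$, and $\mu_0A_0+\mu_1A_1\subset A$ by \eqref{rel}. Lemma~\ref{oned}, with $\varrho(r)=r^{-1-sp}$, shows that the integral in $r$ is nonnegative for almost every $(\omega,t)$.

\emph{The region $t>1$.} Substitute $t=1+\sigma r$, with $\sigma>0$. This part becomes
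\[
\int_{S^{N-1}}\int_0^\infty\Big(\int_0^\infty\chi_\omega(r,1+\sigma r)\,G'(1+\sigma r)\,r^{-sp}\,dr\Big)\,d\sigma\,d\omega .
\]
Fix $\omega$ and $\sigma$. Let now $A:=\{r\geq0:\phi(r\omega)\geq1+\sigma r\}$, and define $A_0,A_1$ in the same way. These sets are again closed and contain $0$. Since $1+\sigma r$ is positive and affine in $r$, \eqref{rel} gives $\mu_0A_0+\mu_1A_1\subset A$. The weight $\varrho(r)=G'(1+\sigma r)r^{-sp}$ is nonincreasing by Lemma~\ref{mono}. By Lemma~\ref{oned}, the inner integral is nonnegative for almost every $(\omega,\sigma)$.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Theorem~\ref{mink}]
Write $v:=u^{1/\alpha}$ and $v_i:=u_i^{1/\alpha}$.

\emph{Step 1: a reduction.} Fix $c_i\in\Omega_i$ and $\theta\in(0,1)$. The function $\theta^\alpha u_i(c_i+(x-c_i)/\theta)$ solves \eqref{prob} in $c_i+\theta(\Omega_i-c_i)\Subset\Omega_i$, with $h_i$ replaced by $\theta h_i(c_i+(x-c_i)/\theta)$. By concavity and positivity, this new function is at most $h_i(x)$, so \eqref{hh} is preserved. Since we may let $\theta\to1$ at the end, we can assume that
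\[
E:=\lambda_0\overline\Omega_0+\lambda_1\overline\Omega_1\subset\Omega .
\]
Arguing by contradiction, suppose that
\[
\Theta:=\max_{x_i\in\overline\Omega_i}\frac{\lambda_0v_0(x_0)+\lambda_1v_1(x_1)}{v(\lambda_0x_0+\lambda_1x_1)}>1 .
\]
Choose $\rho>0$ so small that $E+\overline B_\rho\subset\Omega$ and
\begin{equation}\label{rho}
\Theta^{sp+\beta}\,h(x+a)^\beta>h(x)^\beta\qquad\text{for }x\in E,\ |a|\leq\rho .
\end{equation}

\emph{Step 2: three contact points.} We maximize
\[
\frac{\lambda_0v_0(x_0)+\lambda_1v_1(x_1)}{v(z)}\,\exp\big(-n|z-\lambda_0x_0-\lambda_1x_1|^k\big)
\]
over $x_i\in\overline\Omega_i$ and $|z-\lambda_0x_0-\lambda_1x_1|\leq\rho$. Let $(x_0,x_1,z)$ be a maximum point, and set
\[
\bar x:=\lambda_0x_0+\lambda_1x_1,\quad a:=z-\bar x,\quad V_i:=v_i(x_i),\quad V:=\lambda_0V_0+\lambda_1V_1 .
\]
The maximum is at least $\Theta$. Hence $V/v(z)\geq\Theta$, and $|a|<\rho$ once $n$ is fixed large enough. Let $I:=\{i:V_i>0\}$, which is nonempty. Note that $x_i\in\Omega_i$ for $i\in I$.

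Varying only $z$, and then only $x_i$ with $i\in I$, we find for small $y$
\begin{align*}
\frac{V}{v(z)}\,v(z+y)&\geq V\exp\big(n|a|^k-n|a+y|^k\big),\\
v_i(x_i+y)&\leq V_i+\frac V{\lambda_i}\Big(\exp\big(n|a-\lambda_iy|^k-n|a|^k\big)-1\Big).
\end{align*}
Both right-hand sides are smooth in $y$, with gradient $\xi:=-nkV|a|^{k-2}a$ at $y=0$. If $\xi=0$, then $a=0$ and they are constant up to $O(|y|^k)$. Define
\[
\phi(y):=\frac{v(z+Vy)}{v(z)},\qquad \phi_i(y):=\frac{v_i(x_i+V_iy)}{V_i},\qquad\mu_i:=\frac{\lambda_iV_i}V\qquad(i\in I).
\]
At the origin, $\phi$ is touched from below and each $\phi_i$ is touched from above, all with the same slope $\xi$. If $I$ has only one element $i$, we set $\mu_{1-i}:=0$ and $\phi_{1-i}:=\phi_i$.

Next we vary the three points together, keeping $a$ fixed. This gives
\[
\frac V{v(z)}\,v(\lambda_0x_0'+\lambda_1x_1'+a)\geq\lambda_0v_0(x_0')+\lambda_1v_1(x_1')\qquad\text{for }x_i'\in\overline\Omega_i .
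\]
Take $x_i'=x_i+V_iy_i$, which lies in $\Omega_i$ if $i\in I$ and $\phi_i(y_i)>0$, and equals $x_i$ if $i\notin I$. Then $\lambda_0x_0'+\lambda_1x_1'+a=z+V(\mu_0y_0+\mu_1y_1)$. Dividing by $V$, we obtain \eqref{rel}.

\emph{Step 3: conclusion.} We apply Lemma~\ref{touch} at the origin to $\phi^\alpha$ and $\phi_i^\alpha$, which are rescalings of $u$ and $u_i$. Since $\alpha(\gamma+p-1)=sp+\beta$, we get, using also \eqref{rho},
\begin{align}
\Lp(\phi_i^\alpha)(0)&\leq V_i^{sp-\alpha(p-1)}\,h_i(x_i)^\beta\,V_i^{-\alpha\gamma}=\Big(\frac{h_i(x_i)}{V_i}\Big)^\beta\qquad(i\in I),\label{up}\\
\Lp(\phi^\alpha)(0)&\geq V^{sp}\,v(z)^{-sp-\beta}\,h(z)^\beta\geq\Theta^{sp+\beta}\Big(\frac{h(z)}V\Big)^\beta>\Big(\frac{h(\bar x)}V\Big)^\beta.\label{low}
\end{align}
By \eqref{int}, each of $G(\phi)$, $G(\phi_0)$, $G(\phi_1)$ differs from $J(\alpha\xi\cdot y)$ by a function integrable against $|y|^{-N-sp}$ in $B_1$. They are also bounded. So Proposition~\ref{key} applies, and \eqref{keyineq} reads
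\[
\Lp(\phi^\alpha)(0)\leq\sum_{i\in I}\mu_i\,\Lp(\phi_i^\alpha)(0).
\]
By \eqref{up} and the concavity of $t\mapsto t^\beta$, the right-hand side is at most
\[
\Big(\frac1V\sum_{i\in I}\lambda_ih_i(x_i)\Big)^\beta\leq\Big(\frac{h(\bar x)}V\Big)^\beta .
\]
The last inequality is \eqref{hh}; if one of the $x_i$ lies on $\partial\Omega_i$, we approximate it from inside and use $h_i>0$. This contradicts \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Existence is Proposition~\ref{exist}. Let $u,\tilde u$ be solutions, and apply Theorem~\ref{mink} with $\Omega_i=\Omega$, $h_i=h$ and $u_0=u_1=\tilde u$. The choice $x_0=x_1$ gives $u\geq\tilde u$, and exchanging the two functions gives $u=\tilde u$. For general $x_0,x_1$, the same inequality is the concavity of $u^{1/\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BM}]
We recall the Borell--Brascamp--Lieb inequality \cite{BL,Ga}. Let $m>0$, and let $g,g_0,g_1\geq0$ be integrable, with $g_0,g_1$ nontrivial. If $g(\lambda_0x_0+\lambda_1x_1)^{1/m}\geq\sum_i\lambda_ig_i(x_i)^{1/m}$ whenever $g_0(x_0)g_1(x_1)>0$, then $(\int g)^{1/(N+m)}\geq\sum_i\lambda_i(\int g_i)^{1/(N+m)}$. By Theorem~\ref{mink}, this applies to $g=u^r$ and $g_i=u_i^r$, with $m=\alpha r$.
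\end{proof}

\section{Proof of the optimality results}

We prove the three parts of Theorem~\ref{opt} in turn. When $N\geq2$, we write $x=(x_1,x')\in\R\times\R^{N-1}$.

\subsection{The exponent}
Let $t,\e\in(0,1/2)$ and $\Omega:=\{0<x_1<1,\ |x'|<\e x_1\}$, and suppose that $u^{1/a}$ is concave. The constants $c,C>0$ below do not depend on $t$ or $\e$.

By Theorem~\ref{mink}, $u$ lies above the solution in the ball $B_{\e/4}(e_1/2)$. Scaling and concavity give, at $x:=te_1$,
\begin{equation}\label{c1}
u(x)\geq(2t)^a\,u(e_1/2)\geq c\,t^a\e^\alpha .
\end{equation}
By uniqueness, $u$ is even in $x'$. So $u^{1/a}$ has a supporting affine function at $x$ that depends on the first variable only. Thus $u\leq u(x)\psi$ in $\R^N$, where
\[
\psi(y):=\big((1+b(y_1-t))^+\big)^a\,\one_{B_2(x)}(y).
\]
Here $|b|\leq1/t$, because the affine function is nonnegative for $0\leq y_1\leq1$. In particular $u$ is touched from above at $x$, and Lemma~\ref{touch} gives $\Lp u(x)\leq u(x)^{-\gamma}$.

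Since $J(1-(1+\eta)^a)+J(a\eta)=O(|\eta|^p)$ for $|\eta|\leq1/2$, we have $\Lp\psi(x)\geq-C_t$, with $C_t$ independent of $\e$. On the set $\{|y_1-t|<\e t,\ 2\e t<|y'|<3\e t\}$ we have $u=0$, and $\psi\geq1/2$ if $\e$ is small. Therefore
\[
u(x)^{-\gamma}\geq\Lp u(x)\geq u(x)^{p-1}\big(c\,(\e t)^{-sp}-C_t\big).
\]
For $\e$ small in terms of $t$, this yields $u(x)\leq C(\e t)^\alpha$. With \eqref{c1} we get $t^a\leq Ct^\alpha$, which is false for small $t$. This proves (i).

\subsection{Large values of $p$}
Here $\alpha=sp/(p-1)$. Suppose that $v=u^{1/\alpha}$ is concave along a sequence $p\to\infty$. We may assume that $sp>1$, so that $u$ is continuous, and that $s<\alpha\leq\sigma:=(1+s)/2$. The constants $c,C>0$ depend only on $s$.

The function $u$ is symmetric about $1$, and we set $M:=u(1)=\max u$. It is locally Lipschitz in $\Omega$, and $p-1>sp$. Hence the integrals
\[
D(x):=\int_\R\frac{((u(x)-u(y))^+)^{p-1}}{|x-y|^{1+sp}}\,dy,\qquad U(x):=\int_\R\frac{((u(y)-u(x))^+)^{p-1}}{|x-y|^{1+sp}}\,dy
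\]
are finite and continuous in $\Omega$, and the equation reads $D=U+1/2$. Set
\[
\Psi(x):=\frac1p\Big(\frac{v(x)}x\Big)^{sp}=\frac{u(x)^{p-1}}{p\,x^{sp}} .
\]
By concavity, $v(x)/x$ is nonincreasing. We first collect three estimates for $x\in(0,1]$.

The points $y<0$ contribute $\Psi(x)/s$ to $D(x)$. For $0<y<x$ we have $u(y)\geq u(x)y/x$, so these points contribute at most $p\Psi(x)/(p-1-sp)$. By symmetry, the points $y>1$ contribute no more than the points $y<1$. Hence
\begin{equation}\label{p1}
c\,\Psi(x)\leq1+U(x)\leq C\,\Psi(x).
\end{equation}
For $t>1$ we have $u(tx)\leq t^\alpha u(x)$. So, for fixed $T>1$, the points $y\in(x,Tx)$ contribute to $U(x)$ at most
\begin{equation}\label{p2}
p\,\Psi(x)\int_1^T\Big(\frac{t^\alpha-1}{(t-1)^\alpha}\Big)^{p-1}\frac{dt}{t-1}=o(1)\,\Psi(x)\qquad\text{as }p\to\infty .
\end{equation}
Indeed, the ratio in parentheses is at most $(t-1)^{1-\alpha}$, and it is bounded by a constant smaller than $1$ that depends only on $s$ and $T$. Finally, for $y\in(1/2,1)$ we have $u(y)\geq M/2$, and $u(y)^{p-1}\geq cp\,y^{sp}$ by \eqref{p1}. Thus
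\begin{equation}\label{p3}
U(x)\geq cp\,\big((1-2u(x)/M)^+\big)^{p-1}\qquad\text{for }x\leq1/2 .
\end{equation}

By \eqref{p1} and \eqref{p2} with $T=3$, we have $U(1/2)\to0$. By \eqref{p3}, $U>1$ near $0$. So there is $\bar x\in(0,1/2)$ with $U(\bar x)=1$, and \eqref{p3} forces
\begin{equation}\label{p4}
p\,u(\bar x)/M\to\infty .
\end{equation}
Concavity gives $v(\bar x)\geq\frac23v(\bar x/2)+\frac13v(2\bar x)$. Dividing by $\bar x$ and using the arithmetic--geometric mean inequality, we get $\Psi(\bar x)^3\geq\Psi(\bar x/2)\Psi(2\bar x)^2$. Then \eqref{p1} yields $\Psi(\bar x/2)\leq C$. Consequently, for large $p$,
\begin{equation}\label{p5}
U(\bar x/2)\leq C,\qquad u(\bar x/2)\leq\theta\,u(\bar x),\quad\theta:=2^{-s/2}.
\end{equation}

Now let $y=t\bar x$, with $t\geq T$ and $u(y)>u(\bar x)$. The ratio of the integrands of $U(\bar x/2)$ and $U(\bar x)$ at $y$ is $(1+a)^{p-1}(1+b)^{-1-sp}$, where
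\[
a:=\frac{u(\bar x)-u(\bar x/2)}{u(y)-u(\bar x)}\geq(1-\theta)\max\Big\{\frac1{t^\sigma-1},\frac{u(\bar x)}M\Big\},\qquad b:=\frac1{2(t-1)} .
\]
Fix $T=T(s)$ so large that $b\leq\min\{1,a/2\}$. Since $1+sp\leq p-1$ for large $p$, the ratio is at least $(1+a/4)^{p-1}$. By \eqref{p4}, this tends to infinity uniformly in $y$. By \eqref{p2}, these points $y$ contribute $1-o(1)$ to $U(\bar x)$. Hence $U(\bar x/2)\to\infty$, against \eqref{p5}. This proves (ii).

\subsection{The first eigenfunction}
Let $\Omega_L:=\{|x'|+|x_1|/L<1\}$, with $L$ large. Let $\Lambda_L$ be its first eigenvalue, and let $u>0$ be the eigenfunction with $\|u\|_{L^p}=1$. The eigenvalue is simple \cite{FP}, so $u$ is even in $x_1$. Set
\[
P(t):=\int_{\{x_1>t\}}u^p\,dx,\qquad\text{so that }P(0)=\tfrac12 .
\]

\emph{An upper bound.} Let $\Lambda>0$ be the infimum of $[\varphi]^p/\|\varphi\|_{L^p}^p$ over $C^\infty_c(\{|x'|<1\})$. Then $\Lambda_L\to\Lambda$, since the sets $\Omega_L$ exhaust this cylinder. Fix $\theta\in(0,1/8)$, and let $\zeta(x):=\min\{1,(|x_1|/(\theta L)-1)^+\}$. The function $\zeta u$ has compact support in $\{|x'|<1-\theta/2\}$. By scaling,
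\[
[\zeta u]^p\geq(1-\theta/2)^{-sp}\Lambda\,\|\zeta u\|_{L^p}^p .
\]
For $\zeta(x)\geq\zeta(y)$, put $X:=\zeta(x)|u(x)-u(y)|$ and $Y:=u(y)(\zeta(x)-\zeta(y))$. Then $|(\zeta u)(x)-(\zeta u)(y)|\leq X+Y$ and, for any $\eta\in(0,1)$,
\[
J(u(x)-u(y))\big((\zeta^pu)(x)-(\zeta^pu)(y)\big)\geq X^p-pX^{p-1}Y\geq(1-\eta)(X+Y)^p-C_\eta Y^p .
\]
Testing the equation with $\zeta^pu$ therefore gives
\[
(1-\eta)[\zeta u]^p\leq\Lambda_L\|\zeta u\|_{L^p}^p+C_\eta(\theta L)^{-sp}.
\]
Choosing $\eta$ with $(1-\eta)(1-\theta/2)^{-sp}>1$, we obtain $P(2\theta L)\leq C_\theta L^{-sp}$ for large $L$.

Suppose now that $u$ is log-concave. By Pr\'ekopa's theorem, which says that marginals of log-concave functions are log-concave \cite{Ga}, so is $P$. Hence
\begin{equation}\label{e1}
P(L/4)\leq\big(2P(2\theta L)\big)^{1/(8\theta)}\leq C_\theta\,L^{-sp/(8\theta)} .
\end{equation}

\emph{A lower bound.} Let $F:=\Omega_L\cap\{x_1<0\}$. By the Sobolev embedding, $u$ is bounded in $L^r(\R^N)$ for some $r>p$, uniformly in $L$. Since $\int_Fu^p=1/2$, H\"older's inequality gives $\int_Fu^{p-1}\geq c>0$.

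Let $B:=B_{1/4}(Le_1/2)\subset\Omega_L$, and let $\tau\in W^{s,p}_0(B)$ solve $\Lp\tau=1$. Define $\delta$ by $\delta^{p-1}=L^{-N-sp-1}$, and set $w:=\delta\tau$ and $\varphi:=(w-u)^+$. Since $\Lp u\geq0$ in $B$,
\[
\int_{\R^{2N}}\frac{\big(J(w(x)-w(y))-J(u(x)-u(y))\big)(\varphi(x)-\varphi(y))}{|x-y|^{N+sp}}\,dx\,dy\leq\delta^{p-1}\int_B\varphi\,dx .
\]
The integrand is nonnegative. For $x\in B$ and $y\in F$, it is at least
\[
(2L)^{-N-sp}\big((u(y)-\delta\|\tau\|_\infty)^+\big)^{p-1}\varphi(x).
\]
As $\delta^{p-1}|F|\to0$, the left-hand side is at least $cL^{-N-sp}\int_B\varphi$ for large $L$. By the choice of $\delta$, this forces $\varphi\equiv0$. Thus $u\geq\delta\tau$, and
\[
P(L/4)\geq c\,L^{-p(N+sp+1)/(p-1)} .
\]
If $\theta$ was fixed small enough, this contradicts \eqref{e1} for large $L$. This proves (iii). \qed

\begin{thebibliography}{99}

\bibitem{AGW} R. Arora, J. Giacomoni, G. Warnault, \emph{Regularity results for a class of nonlinear fractional Laplacian and singular problems}, NoDEA Nonlinear Differential Equations Appl. 28 (2021).

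\bibitem{BKM} R. Ba\~nuelos, T. Kulczycki, P. J. M\'endez-Hern\'andez, \emph{On the shape of the ground state eigenfunction for stable processes}, Potential Anal. 24 (2006), 205--221.

\bibitem{BRS} A. Biswas, S. Roy, A. Sen, \emph{Strong comparison principle and symmetry results for the fractional $p$-Laplacian}, arXiv:2606.08559.

\bibitem{Bo} C. Borell, \emph{Greenian potentials and concavity}, Math. Ann. 272 (1985), 155--160.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{CS} L. Caffarelli, L. Silvestre, \emph{Regularity theory for fully nonlinear integro-differential equations}, Comm. Pure Appl. Math. 62 (2009), 597--638.

\bibitem{CMSS} A. Canino, L. Montoro, B. Sciunzi, M. Squassina, \emph{Nonlocal problems with singular nonlinearity}, Bull. Sci. Math. 141 (2017), 223--250; arXiv:1607.00056.

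\bibitem{CCS} A. Colesanti, P. Cuoghi, P. Salani, \emph{Brunn--Minkowski inequalities for two functionals involving the $p$-Laplace operator}, Appl. Anal. 85 (2006), 45--66.

\bibitem{FP} G. Franzina, G. Palatucci, \emph{Fractional $p$-eigenvalues}, Riv. Math. Univ. Parma 5 (2014), 373--386.

\bibitem{GS} M. Gallo, M. Squassina, \emph{Concavity and perturbed concavity for $p$-Laplace equations}, J. Differential Equations (2025).

\bibitem{Ga} R. J. Gardner, \emph{The Brunn--Minkowski inequality}, Bull. Amer. Math. Soc. 39 (2002), 355--405.

\bibitem{IMS} A. Iannizzotto, S. Mosconi, M. Squassina, \emph{Global H\"older regularity for the fractional $p$-Laplacian}, Rev. Mat. Iberoam. 32 (2016), 1353--1392.

\bibitem{Ke} A. U. Kennington, \emph{Power concavity and boundary value problems}, Indiana Univ. Math. J. 34 (1985), 687--704.

\bibitem{Ko} N. J. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.

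\bibitem{KKL} J. Korvenp\"a\"a, T. Kuusi, E. Lindgren, \emph{Equivalence of solutions to fractional $p$-Laplace type equations}, J. Math. Pures Appl. 132 (2019), 1--26.

\bibitem{Ku} T. Kulczycki, \emph{On concavity of solutions of the Dirichlet problem for the equation $(-\Delta)^{1/2}\varphi=1$ in convex planar regions}, J. Eur. Math. Soc. 19 (2017), 1361--1420.

\bibitem{ML} L. G. Makar-Limanov, \emph{Solution of Dirichlet's problem for the equation $\Delta u=-1$ in a convex region}, Math. Notes 9 (1971), 52--53.

\bibitem{MR} E. Milman, L. Rotem, \emph{Complemented Brunn--Minkowski inequalities and isoperimetry for homogeneous and non-homogeneous measures}, Adv. Math. 262 (2014), 867--908.

\bibitem{NR} M. Novaga, B. Ruffini, \emph{Brunn--Minkowski inequality for the $1$-Riesz capacity and level set convexity for the $1/2$-Laplacian}, J. Convex Anal. 22 (2015), 1125--1134.

\bibitem{Sa} S. Sakaguchi, \emph{Concavity properties of solutions to some degenerate quasilinear elliptic Dirichlet problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 14 (1987), 403--421.

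\bibitem{Sal} P. Salani, \emph{Combination and mean width rearrangements of solutions to elliptic equations in convex sets}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 763--783.

\bibitem{YZ} D. Ye, W. Zhang, \emph{Comparison principles and symmetry for subquadratic fractional $p$-Laplacian equations}, arXiv:2609.02626.

\end{thebibliography}

\end{document}
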